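\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\cstar}{\ensuremath{\mathrm{C}^*}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
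\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Stable coronas and Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ and $B$ be separable \cstar-algebras.
Assuming the Open Colouring Axiom, we prove that every isomorphism between the coronas of $\cK\otimes A$ and $\cK\otimes B$ is induced, up to an inner automorphism, by an isomorphism $\cK\otimes A\to\cK\otimes B$.
The stable corona is then a complete invariant for Morita equivalence, and its outer automorphism group is the Picard group.
When $A$ is $\cO_\infty$-stable, we show in ZFC that its stable corona determines it up to Morita equivalence.
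Neither result assumes nuclearity, simplicity or the UCT.
Both rest on a ZFC theorem, proved with property (T), which lifts every isomorphism of stable coronas to an isomorphism of sequence algebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The corona of a non-unital \cstar-algebra $A$ is the quotient $\cQ(A)=\cM(A)/A$ of its multiplier algebra.
Two problems from the 1970s have guided the study of isomorphisms between coronas.
The first, attributed to Sakai in \cite{Elliott}, asks whether $\cQ(A)\cong\cQ(B)$ forces $A\cong B$ for separable simple non-unital $A$ and $B$.
The second asks for a description of the isomorphisms themselves, and goes back to the question of Brown, Douglas and Fillmore whether the Calkin algebra $\cQ(\cK)$ has outer automorphisms.
We refer to \cite{FGVV} for a survey.
This article treats both problems for stable \cstar-algebras, whose coronas are the ones that occur in extension theory and $KK$-theory.

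The answer to the second problem depends on set theory.
Under the Continuum Hypothesis, Phillips and Weaver \cite{PW} constructed outer automorphisms of the Calkin algebra, and Coskey and Farah \cite{CF} found automorphisms of $\cQ(\cK\otimes A)$ with non-Borel graph for every separable unital $A$.
On the other hand, Farah \cite{FarahInner} deduced from Todor\v cevi\'c's Open Colouring Axiom (OCA) that the Calkin algebra has only inner automorphisms.
Building on \cite{MV}, Vignati \cite{Vignati} proved from OCA and Martin's Axiom that every isomorphism between coronas of separable \cstar-algebras has Borel graph.
He conjectured that it then also has an algebraic description, and confirmed this in the abelian case.

So far, the step from a Borel isomorphism to an isomorphism of the underlying algebras has relied on Ulam stability, that is, on perturbing approximate $*$-homomorphisms to exact ones.
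This has limited the results to particular classes of nuclear algebras, such as abelian, AF or classifiable ones \cite{MV,Vignati,AFT}.
Alekseev, Farah and Thom \cite{AFT} recently used a failure of Ulam stability to refute Vignati's conjecture in general.
Our first main result shows that the conjecture is true for all stable algebras, in the following strong form.

\begin{definition*}
An isomorphism $\Phi\colon\cQ(A)\to\cQ(B)$ is \emph{trivial} if $\Phi=\Ad u\circ\bar\alpha$, where $u\in\cQ(B)$ is a unitary and $\bar\alpha$ is induced by an isomorphism $\alpha\colon A\to B$.
\end{definition*}

\begin{theoremi}\label{T.OCA}
Assume OCA, and let $A$ and $B$ be separable \cstar-algebras.
Then every isomorphism $\cQ(\cK\otimes A)\to\cQ(\cK\otimes B)$ is trivial.
Moreover:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\cQ(\cK\otimes A)\cong\cQ(\cK\otimes B)$ if and only if $\cK\otimes A\cong\cK\otimes B$.
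\item $\Out(\cQ(\cK\otimes A))\cong\Out(\cK\otimes A)\cong\Pic(A)$.
\end{enumerate}
\end{theoremi}

Here $\Out$ is the automorphism group modulo conjugations by unitary multipliers, and $\Pic(A)$ is the group of Morita self-equivalences of $A$.
The case $A=B=\bbC$ is the theorem of \cite{FarahInner}, of which we obtain a new and short proof.
We use neither Ulam stability nor the lifting theorems of \cite{FarahInner,MV,Vignati}.

In view of \cite{PW,CF}, the description of the isomorphisms cannot be proved in ZFC.
No such obstruction is known for statement (1).
Farah \cite{FarahT} used property (T), in the manner of Wassermann \cite{Wassermann}, to show in ZFC that $\cQ(\cK)\not\cong\cQ(\cK\otimes\cO_\infty)$.
Farah and Szab\'o \cite{FS} then proved that $\cQ(\cK\otimes A)$ determines which strongly self-absorbing \cstar-algebras are absorbed by $A$.
Our second main result shows that, when $\cO_\infty$ is one of them, the corona determines $\cK\otimes A$ itself.

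\begin{theoremi}[ZFC]\label{T.ZFC}
Let $A$ and $B$ be separable \cstar-algebras with $A\cong A\otimes\cO_\infty$.
Then $\cQ(\cK\otimes A)\cong\cQ(\cK\otimes B)$ if and only if $\cK\otimes A\cong\cK\otimes B$.
\end{theoremi}

These algebras need not be simple or exact, and the proof uses no classification theorem.
Both main results are derived from the following one.
We write $\cN(A)=\ell^\infty(\cM(A))/c_0(A)$ for the corona of $c_0(A)$, and $\pi_n\colon\cN(A)\to\cQ(A)$ for the map given by the $n$-th coordinate.

\begin{theoremi}[ZFC]\label{T.cover}
Let $A$ and $B$ be $\sigma$-unital stable \cstar-algebras, and let $\Phi\colon\cQ(A)\to\cQ(B)$ be an isomorphism.
Then there are an isomorphism $\Psi\colon\cN(A)\to\cN(B)$ and unitaries $u_n\in\cQ(B)$ such that
\[
\pi_n\circ\Psi=\Ad u_n\circ\Phi\circ\pi_n,\qquad n\in\bbN.
\]
\end{theoremi}

The starting point for Theorem~\ref{T.cover} is the construction in \cite[\S4]{FS}, which exhibits $\cN(A)$ as a quotient of the relative commutant of a property (T) group in $\cQ(A)$.
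In Section~\ref{S.T} we show that this construction depends only on the abstract \cstar-algebra $\cQ(A)$.
Every isomorphism preserves the group up to unitary conjugacy, and the kernel of the quotient map is determined by the invariant states.

One may think of $\Psi$ as a sequence of increasingly accurate approximate isomorphisms from $A$ to $B$.
Since all of them lift the same map $\Phi$, they can be compared with one another.
We show that the sequence is Cauchy up to unitary equivalence, and this takes the place of Ulam stability.
In Section~\ref{S.Oinfty} the comparison is made by an index computation, which proves Theorem~\ref{T.ZFC}.
In Section~\ref{S.OCA} it is made uniformly on the unit ball, which proves Theorem~\ref{T.OCA}.

Section~\ref{S.Applications} contains applications.
Sakai's question has a positive answer in ZFC for simple $\cO_\infty$-stable algebras, and under OCA for all simple algebras that are stable or purely infinite.
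In ZFC, the stable corona of any $\sigma$-unital $A$ determines the ultrapowers of $\cK\otimes A$, and the Calkin algebra is the corona of no $\sigma$-unital stable algebra other than $\cK$.
We do not know whether Theorem~\ref{T.OCA}(1) holds in ZFC for all separable algebras.

\section{Preliminaries}\label{S.Prelim}

The \cstar-algebras $A$ and $B$ are always assumed to be nonzero.
We write $A_{\le1}$ for the unit ball and $\pi\colon\cM(A)\to\cQ(A)$ for the quotient map.
An isomorphism and its extension to the multiplier algebras are denoted by the same letter.
We have $0\in\bbN$.

\subsection{Stable \cstar-algebras and sequence algebras}

For every stable \cstar-algebra $A$ we fix isometries $s_j\in\cM(A)$, $j\in\bbN$, with $\sum_js_js_j^*=1$ strictly, and put $q_j=\sum_{i\ge j}s_is_i^*$.
Then
\begin{equation}\label{eq.tail}
\lim_j\|aq_j\|=0\quad(a\in A),\qquad \limsup_j\|s_j^*xs_j\|\le\|\pi(x)\|\quad(x\in\cM(A)).
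\end{equation}
The class in $\cN(A)$ of a bounded sequence is written $[x_n]$.
Thus $[x_n]=0$ means that $\|x_n\|\to0$ and that every $x_n$ belongs to $A$.
We identify $\cM(A)$ with the constant sequences.
The common kernel of the maps $\pi_n$ is the ideal $A_\infty=\ell^\infty(A)/c_0(A)$.
Each $S\subseteq\bbN$ gives a central projection $1_S\in\cN(A)$.

A \emph{tail projection} is an element $q=[q_{j(n)}]$ of $\cN(A)$, where $j\colon\bbN\to\bbN$ is any function.
Its \emph{associated isometry} $s=[s_{j(n)}]$ satisfies $qs=s$.

\begin{lemma}\label{L.basic}
Let $A$ be a stable \cstar-algebra.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{basic.tail} Every separable subset of $A_\infty$ is annihilated on both sides by a tail projection.
\item\label{basic.centre} No nonzero element of $A_\infty$ is central in $\cN(A)$.
\item\label{basic.ann} If $[x_n]A_\infty=0$, then $\|x_n\|\to0$.
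\item\label{basic.unitary} If $w\in\cN(A)$ and $(1-w^*w)A_\infty=(1-ww^*)A_\infty=0$, then there are unitaries $u_n\in\cM(A)$ such that $\Ad w=\Ad[u_n]$ on $A_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \ref{basic.tail} follows from \eqref{eq.tail} by diagonalization.
If $z\in A_\infty$ is central and $s$ is associated with a tail projection annihilating $z$, then $z=s^*zs=0$.
For \ref{basic.ann}, choose contractions $a_n\in A$ with $\|x_na_n\|\ge\|x_n\|/2$.
In \ref{basic.unitary}, write $w=[w_n]$.
By \ref{basic.ann}, both $w_n^*w_n$ and $w_nw_n^*$ tend to $1$ in norm.
Polar decomposition gives unitaries $u_n$ with $\|u_n-w_n\|\to0$.
\end{proof}

\subsection{Covers and reparametrizations}

\begin{definition}
Let $A$ and $B$ be stable.
An isomorphism $\Psi\colon\cN(A)\to\cN(B)$ \emph{covers} an isomorphism $\Phi\colon\cQ(A)\to\cQ(B)$ if there are unitaries $u_n\in\cQ(B)$ such that $\pi_n\circ\Psi=\Ad u_n\circ\Phi\circ\pi_n$ for all $n$.
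\end{definition}

This relation is compatible with inverses and compositions.
It is unaffected by composing either $\Phi$ or $\Psi$ with an inner automorphism.
Suppose that $\Psi$ covers $\Phi$.
Then $\Psi(A_\infty)=B_\infty$.
The central element $\Psi(1_S)-1_S$ belongs to $B_\infty$, so Lemma~\ref{L.basic}\ref{basic.centre} gives
\begin{equation}\label{eq.central}
\Psi(1_S)=1_S,\qquad S\subseteq\bbN.
\end{equation}
By a \emph{reparametrization} we mean a strictly increasing map $\eta\colon\bbN\to\bbN$.
By \eqref{eq.central} we can restrict $\Psi$ to the coordinates in the range of $\eta$.
This gives another cover $\Psi^\eta$ of $\Phi$, determined by
\[
\Psi^\eta[x_{\eta(n)}]=[y_{\eta(n)}]\quad\text{whenever}\quad\Psi[x_n]=[y_n].
\]
Finally, suppose that an automorphism $\beta$ of $\cN(A)$ covers the identity.
Lifting the unitaries $u_n$ to contractions $X_n\in\cM(A)$, we obtain $X=[X_n]$ with
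\begin{equation}\label{eq.X}
1-X^*X,\quad 1-XX^*,\quad \beta(x)-XxX^*\ \in\ A_\infty\qquad(x\in\cN(A)).
\end{equation}

The next lemma is an abstract form of the technique of intertwining through reparametrizations; compare \cite[\S4]{Gabe}.

\begin{lemma}\label{L.Cauchy}
Let a group $G$ act isometrically on a complete metric space $(Y,d)$.
Let $(y_n)$ be a sequence in $Y$ such that
\[
\lim_n\inf_{g\in G}d(y_{\eta(n)},gy_{\eta'(n)})=0
\]
for all reparametrizations $\eta,\eta'$.
Then $(g_ny_{\eta(n)})$ converges for some reparametrization $\eta$ and some $g_n\in G$.
\end{lemma}

\begin{proof}
The sequence is Cauchy for the pseudometric $d'(y,y')=\inf_gd(y,gy')$.
Choose $\eta$ with $d'(y_{\eta(n)},y_{\eta(n+1)})<2^{-n}$.
Then choose $g_n$ recursively so that $d(g_ny_{\eta(n)},g_{n+1}y_{\eta(n+1)})<2^{-n}$.
\end{proof}

\section{Property (T) and isomorphisms of stable coronas}\label{S.T}

In this section we prove Theorem~\ref{T.cover}.
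Throughout, $A$ and $B$ are $\sigma$-unital and stable.

\begin{notation}
Let $\Gamma=\mathrm{SL}_3(\mathbb Z)$, with a finite generating set $F$.
Property (T) provides $c>0$ such that
\begin{equation}\label{eq.gap}
\|\xi-P\xi\|^2\le c\sum_{g\in F}\|g\xi-\xi\|^2
\end{equation}
for every vector $\xi$ in a unitary representation of $\Gamma$, where $P$ projects onto the invariant vectors \cite[Proposition~12.1.6]{BO}.
Since $\Gamma$ is infinite and residually finite, it has pairwise inequivalent irreducible representations $\rho_n\colon\Gamma\to\cU(k_n)$, $n\in\bbN$.
Let $\rho=\bigoplus_n\rho_n$ act on $H=\bigoplus_n\bbC^{k_n}$, and let $p_n$ project onto the $n$-th summand.

Let $\cH$ be the space of Hilbert--Schmidt operators on $H$.
For any Hilbert space $L$, the group $\Gamma$ acts on $\cH\otimes L$ by $\Ad\rho(g)\otimes1$.
By Schur's lemma, the invariant vectors are those of the form
\begin{equation}\label{eq.invariant}
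\sum_nk_n^{-1/2}p_n\otimes\zeta_n,\qquad\zeta_n\in L,\quad\sum_n\|\zeta_n\|^2<\infty.
\end{equation}

Relabel the isometries $s_j\in\cM(A)$ as $t_{n,i}$, for $n\in\bbN$ and $1\le i\le k_n$.
They identify $A$ with $\cK(H)\otimes A$.
Let $t_n=t_n^A$ be the row $(t_{n,1},\dots,t_{n,k_n})$.
For $g\in\Gamma$, $x\in\cM(A)$ and $(x_n)\in\ell^\infty(\cM(A))$, put
\begin{gather*}
U_g=\sum_nt_n\rho_n(g)t_n^*,\qquad \Theta((x_n))=\sum_nt_n(1\otimes x_n)t_n^*,\\
E_n(x)=\frac1{k_n}\sum_it_{n,i}^*xt_{n,i},\qquad E(x)=(E_n(x))_n.
\end{gather*}
The infinite sums converge strictly, and $U_g$ corresponds to $\rho(g)\otimes1$.
The map $\Theta$ is a unital $*$-homomorphism whose range commutes with all $U_g$.
The map $E$ is unital and completely positive, and it satisfies
\[
E\circ\Ad U_g=E,\qquad E(\Theta(y)x\Theta(z))=yE(x)z.
\]
Since $E(A)\subseteq c_0(A)$ and $\Theta(c_0(A))\subseteq A$, there are induced maps $E\colon\cQ(A)\to\cN(A)$ and $\Theta\colon\cN(A)\to\cQ(A)$, with $E\circ\Theta=\id$.
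We set
\[
\kappa_A(g)=\pi(U_g),\qquad D(A)=\cQ(A)\cap\kappa_A(\Gamma)'.
\]
\end{notation}

These are the maps of \cite[\S4]{FS}.
The following lemma is stated without proof in \cite[Remark~4.6]{FS}, and a weaker form is proved in \cite[Theorem~4.4]{FS}.

\begin{lemma}\label{L.mult}
The restriction $E\colon D(A)\to\cN(A)$ is a surjective $*$-homomorphism.
\end{lemma}

\begin{proof}
Represent $A$ faithfully and nondegenerately on a Hilbert space $L$, and fix $\zeta\in L$ and $n\in\bbN$.
Let $e_{\lambda\mu}$ be the matrix units of $\cK(H)$, indexed by the pairs $(m,i)$.
For $x\in\cM(A)$ put
\[
\hat x=k_n^{-1/2}\sum_\lambda\sum_{i\le k_n}e_{\lambda,(n,i)}\otimes t_\lambda^*xt_{n,i}\zeta\ \in\ \cH\otimes L.
\]
The map $x\mapsto\hat x$ is linear and $\Gamma$-equivariant, and $\|\hat x\|^2=\langle E_n(x^*x)\zeta,\zeta\rangle$.
By \eqref{eq.invariant} we have $P\hat x=k_n^{-1/2}p_n\otimes E_n(x)\zeta$.
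Since $\zeta$ and $n$ were arbitrary, \eqref{eq.gap} gives
\[
0\le E(x^*x)-E(x)^*E(x)\le c\sum_{g\in F}E\big(|U_gxU_g^*-x|^2\big).
\]
If $\pi(x)\in D(A)$, the right-hand side belongs to the ideal $c_0(A)$.
Thus $D(A)$ lies in the multiplicative domain of the induced map $E$.
Surjectivity follows from $\Theta(\cN(A))\subseteq D(A)$.
\end{proof}

We next describe the kernel of this homomorphism without referring to $A$.
A state on $\cQ(A)$ is called \emph{invariant} if it is invariant under $\Ad\kappa_A(g)$ for all $g\in\Gamma$.
The argument is a noncommutative version of the fact that spectral gap implies uniqueness of invariant means \cite{Rosenblatt}.

\begin{lemma}\label{L.states}
A positive element $x\in\cQ(A)$ satisfies $E(x)=0$ if and only if $\varphi(x)=0$ for every invariant state $\varphi$.
\end{lemma}

\begin{proof}
Composing a state of $\cN(A)$ with $E$ gives an invariant state, which proves the ``if'' part.

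For the converse, we first claim that
\begin{equation}\label{eq.PS}
\psi(a)\le2\|E(a)\|+2c\sum_{g\in F}\|\psi-\psi\circ\Ad U_g\|
\end{equation}
for every positive contraction $a\in A$ and every positive functional $\psi$ on $A$ of norm at most one.
Here $\|E(a)\|=\sup_n\|E_n(a)\|$.

Let $L$ be the Hilbert space of the standard form of $A^{**}$.
Under the identification $A=\cK(H)\otimes A$, the bidual $\cB(H)\bar\otimes A^{**}$ is in standard form on $\cH\otimes L$.
The canonical implementation $U_gJU_gJ$ of $\Ad U_g$ is $\Ad\rho(g)\otimes1$.
Let $\xi$ be the vector in the positive cone that represents $\psi$.
Then $g\xi$ lies in the cone and represents $\psi\circ\Ad U_g^*$.
The Powers--St\o rmer inequality for standard forms \cite[Lemma~2.10]{Haagerup} gives
\[
\|g\xi-\xi\|^2\le\|\psi-\psi\circ\Ad U_g\|.
\]
Writing $P\xi$ as in \eqref{eq.invariant}, we have
\[
\|a^{1/2}P\xi\|^2=\sum_n\langle E_n(a)\zeta_n,\zeta_n\rangle\le\|E(a)\|.
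\]
Since $\psi(a)=\|a^{1/2}\xi\|^2\le2\|a^{1/2}P\xi\|^2+2\|\xi-P\xi\|^2$, the claim follows from \eqref{eq.gap}.

Now consider the function
\[
(\psi,(y_g)_{g\in F})\mapsto\psi\Big(a-\sum_{g\in F}(y_g-U_gy_gU_g^*)\Big),
\]
where $\psi$ is as above and the $y_g\in A$ are self-adjoint of norm at most $2c$.
It is affine and continuous in each variable, and $\psi$ ranges over a weak$^*$-compact convex set.
By \eqref{eq.PS}, the infimum over $(y_g)$ is at most $2\|E(a)\|$ for each $\psi$.
The minimax theorem allows us to exchange the infimum with the supremum over $\psi$.
Hence for every $\e>0$ there are such $y_g$ with
\begin{equation}\label{eq.cobound}
a\le2\|E(a)\|+\e+\sum_{g\in F}(y_g-U_gy_gU_g^*).
\end{equation}

Let $x\in\cQ(A)$ be a positive contraction with $E(x)=0$, and let $\e>0$.
Lift $x$ to a positive contraction $T\in\cM(A)$, so that $E(T)\in c_0(A)$.
Replacing $T$ by $\Theta(1-e)T\Theta(1-e)$, for a suitable $e$ in an approximate unit of $c_0(A)$, we may assume $\|E(T)\|<\e$.

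A quasicentral approximate unit provides positive $f_j\in A$ such that $\sum_jf_j^2=1$ strictly and $\sum_j\|[f_j,z]\|<\infty$ for $z=T$ and for $z=U_g$, $g\in F$.
The formula $(z_j)\mapsto\sum_jf_jz_jf_j$ defines a unital positive map $\ell^\infty(\cM(A))\to\cM(A)$; see \cite[Lemmas~2.1 and~2.2]{FS}.
Choose $a_j=T^{1/2}e_jT^{1/2}$, with $e_j$ in an approximate unit of $A$, such that $\|f_j(T-a_j)f_j\|<2^{-j}$.
Then $0\le a_j\le T$ and $\pi(\sum_jf_ja_jf_j)=x$.

Let $y_{g,j}$ satisfy \eqref{eq.cobound} for $a_j$, and put $Y_g=\sum_jf_jy_{g,j}f_j$.
Multiplying these inequalities by $f_j$ on both sides and summing, we obtain
\[
x\le3\e+\sum_{g\in F}\pi(Y_g-U_gY_gU_g^*).
\]
So $\varphi(x)\le3\e$ for every invariant state $\varphi$, and $\e$ was arbitrary.
\end{proof}

The first half of the next proof is an absorption argument of the kind used by Voiculescu and Kasparov \cite{Kasparov}.

\begin{lemma}\label{L.conjugate}
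For every isomorphism $\Phi\colon\cQ(A)\to\cQ(B)$ there is a unitary $u\in\cQ(B)$ such that $\Ad u\circ\Phi\circ\kappa_A=\kappa_B$.
\end{lemma}

\begin{proof}
Put $\tau=\Phi\circ\kappa_A$.
We first find an isometry $w\in\cQ(B)$ with $\tau(g)w=w\kappa_B(g)$ for all $g$.
The rows $w_n=\Phi(\pi(t_n^A))$ satisfy
\[
w_m^*w_n=\delta_{mn}1,\qquad\tau(g)w_n=w_n\rho_n(g).
\]
Lift $w_n$ to a row $W_n$ over $\cM(B)$, and $\tau(g)$ to $T_g\in\cM(B)$.
Let $h\in B$ be strictly positive.
We put $R_n=W_ns_{j(n)}$, where each entry is multiplied by $s_{j(n)}$ on the right.
Whatever the choice of the $j(n)$, the matrices
\[
R_m^*R_n-\delta_{mn}1\quad(m\le n),\qquad T_gR_n-R_n\rho_n(g)\quad(g\in F),\qquad hR_n
\]
have entries in $B$.
By \eqref{eq.tail} we can choose $j(n)$ recursively so that all of them have norm less than $4^{-n}$.

Consider the series $W=\sum_nR_n(t_n^B)^*$.
The first estimate shows that its finite partial sums are uniformly bounded.
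It converges after right multiplication by $b\in B$, since $\sum_{n\ge N}t_n^B(t_n^B)^*b\to0$.
It converges after left multiplication by $h$, by the third estimate.
Hence it converges strictly.
Both $W^*W-1$ and $T_gW-WU_g$, for $g\in F$, are sums of absolutely convergent series in $B$.
So $w=\pi(W)$ is as required.

Let $C$ be the relative commutant of $\{\tau(g)\oplus\kappa_B(g)\mid g\in\Gamma\}$ in $M_2(\cQ(B))$.
Let $x$ and $y$ be the classes of $1\oplus0$ and $0\oplus1$ in the Murray--von Neumann semigroup of $C$.
We have shown that $y\le x$, and the same argument for $\Phi^{-1}$ shows that $x\le y$.
The two diagonal corners of $C$ are isomorphic to $D(A)$ and $D(B)$.
These contain unital copies of $\cO_2$ in the range of $\Theta$, so $2x=x$ and $2y=y$.
Writing $x=y+z$, we get $x+y=2y+z=x$.
Symmetrically $x+y=y$, and so $x=y$.
The lower left entry of a partial isometry in $C$ from $1\oplus0$ to $0\oplus1$ is the desired unitary.
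\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.cover}]
By Lemma~\ref{L.conjugate} we may assume $\Phi\circ\kappa_A=\kappa_B$.
Then $\Phi(D(A))=D(B)$, and $\Phi$ induces a bijection between the invariant states.
By Lemma~\ref{L.states}, it maps the kernel of $E|_{D(A)}$ onto the kernel of $E|_{D(B)}$.
By Lemma~\ref{L.mult}, it therefore induces an isomorphism
\[
\Psi=E\circ\Phi\circ\Theta\colon\cN(A)\to\cN(B).
\]

It remains to see that $\Psi$ covers $\Phi$.
Fix $n$.
Property (T) implies that $\cstar(\Gamma)$ contains a projection sent to $1$ by $\rho_n$ and to $0$ by all other $\rho_m$ \cite[Theorem~17.2.4]{BO}.
Its image under $\kappa_A$ is $\pi(t_n^A(t_n^A)^*)$, and likewise for $B$.
The isometries $\Phi(\pi(t_n^A))$ and $\pi(t_n^B)$ thus have the same range projection.
So $\pi(t_n^B)^*\Phi(\pi(t_n^A))$ is a unitary in $M_{k_n}(\cQ(B))$.
It commutes with $\rho_n(\Gamma)$, and hence equals $1\otimes u_n$ for a unitary $u_n\in\cQ(B)$.
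For $x\in\cN(A)$ we conclude that
\[
\pi(t_n^B)^*\,\Phi(\Theta(x))\,\pi(t_n^B)=1\otimes u_n\Phi(\pi_n(x))u_n^*.
\]
Averaging the diagonal entries gives $\pi_n(\Psi(x))=u_n\Phi(\pi_n(x))u_n^*$.
\end{proof}

\section{On coronas of $\cO_\infty$-stable \cstar-algebras}\label{S.Oinfty}

We use two standard results.
The first is due to Cuntz: two full, properly infinite projections in a \cstar-algebra that have the same $K_0$-class are Murray--von Neumann equivalent (\cite{Cuntz}; see \cite[Proposition~4.1.4]{Rordam}).
The second is Elliott's intertwining theorem: separable \cstar-algebras are isomorphic if there are $*$-homomorphisms between them in both directions whose compositions are approximately unitarily equivalent to the identity maps \cite[Corollary~2.3.4]{Rordam}.
In the next proof, two homomorphisms are compared through projections in a relative commutant.
This is Connes' $2\times2$ matrix trick, in the form used in \cite{Gabe}.

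\begin{proposition}\label{P.Oinfty}
Let $A$ be separable, stable and $\cO_\infty$-stable, and let $\beta$ be an automorphism of $\cN(A)$ that covers the identity.
Then there is a unitary $u\in\cN(A)$ such that $\beta(a)=uau^*$ for all $a\in A$.
\end{proposition}

\begin{proof}
In $\cM(A)\subseteq\cN(A)$ consider
\[
\sigma(a)=\sum_js_jas_j^*\quad(a\in A),\qquad V=\sum_js_{j+1}s_j^*,\qquad p=s_0s_0^*=1-VV^*.
\]
The isometry $V$ commutes with $\sigma(A)$.
So do $q$ and $ss_0^*$, for every tail projection $q$ with associated isometry $s$.
Note also that $(1-q)\sigma(A)\subseteq A_\infty$.

Put $\tilde\sigma(a)=\sigma(a)\oplus\beta(\sigma(a))$ and $C=M_2(\cN(A))\cap\tilde\sigma(A)'$.
This algebra has the ideals
\[
C_0=\{x\in C\mid x\tilde\sigma(A)=0\},\qquad C_1=\{x\in C\mid x\tilde\sigma(A)\subseteq M_2(A_\infty)\}.
\]
Let $I=C_1/C_0$, and let $e,e'\in I$ be the classes of $p\oplus0$ and $0\oplus\beta(p)$.
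We check that Cuntz's theorem applies to $e$ and $e'$.

\emph{Step 1: $[e]=[e']$ in $K_0(I)$.}
Take $X$ as in \eqref{eq.X}.
The elements $\beta(\sigma(a))X-X\sigma(a)$ form a separable subset of $A_\infty$.
Let $q$ be a tail projection annihilating them, and put $Y=Xq$.
Then $\beta(\sigma(a))Y=Y\sigma(a)$ for all $a\in A$.
By \eqref{eq.X}, the sets
\begin{equation}\label{eq.Y}
(1-Y^*Y)\sigma(A),\qquad(1-YY^*)\beta(\sigma(A)),\qquad(\beta(V)Y-YV)\sigma(A)
\end{equation}
are contained in $A_\infty$.
Hence $\left(\begin{smallmatrix}0&Y^*\\Y&0\end{smallmatrix}\right)$ defines a unitary in $C/C_1$ that conjugates the image of $V\oplus1$ to the image of $1\oplus\beta(V)$.
Applying the index map $K_1(C/C_1)\to K_0(C_1)$ gives $[p\oplus0]=[0\oplus\beta(p)]$.

\emph{Step 2: $e$ and $e'$ are properly infinite.}
We claim that for every tail projection $q=[q_{j(n)}]$,
\begin{equation}\label{eq.sub}
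1-q\precsim p\quad\text{in }\cN(A)\cap\sigma(A)'.
\end{equation}
Let $(a_i)$ be dense in $A$.
There are unital embeddings $\cO_\infty\to\cM(A)$ that asymptotically commute with $A$ \cite[Theorem~1.4]{FS}.
So for each $n$ we find isometries $r_{n,j}\in\cM(A)$, $j<j(n)$, with orthogonal ranges and with $\sum_j\|[r_{n,j},a_i]\|<2^{-n}$ for $i\le n$.
Put $R_n=\sum_{j<j(n)}s_0r_{n,j}s_j^*$.
Then $R_n^*R_n=1-q_{j(n)}$ and $R_nR_n^*\le p$.
For $a\in A$, the commutators $[R_n,\sigma(a)]=\sum_js_0[r_{n,j},a]s_j^*$ belong to $A$ and tend to zero.
This proves \eqref{eq.sub}.
Taking $j(n)=2$ shows that $p$ is properly infinite in the relative commutant.
So $e$ is properly infinite, and applying $\beta$ shows the same for $e'$.

\emph{Step 3: $e$ and $e'$ are full.}
Let $J$ and $J'$ be the ideals of $I$ that they generate.
If $b\oplus0\in C_1$, then $qb\sigma(A)=0$ for some tail projection $q$.
Thus $b\oplus0$ equals $(1-q)b\oplus0$ modulo $C_0$, and its class lies in $J$ by \eqref{eq.sub}.
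It follows that $(1\oplus0)I\subseteq J$.
Applying $\beta$, we similarly get $(0\oplus1)I\subseteq J'$.
Hence $I=J+J'$, and it suffices to show that $e\in J'$ and $e'\in J$.

By \eqref{eq.Y}, some tail projection annihilates both $(1-Y^*Y)\sigma(A)$ and $\beta^{-1}(1-YY^*)\sigma(A)$.
Let $s$ be its associated isometry.
The matrices
\[
\begin{pmatrix}0&0\\Yss_0^*&0\end{pmatrix},\qquad\begin{pmatrix}0&Y^*\beta(ss_0^*)\\0&0\end{pmatrix}
\]
define elements $z\in(0\oplus1)I$ and $z'\in(1\oplus0)I$.
They satisfy $z^*z=e$ and $z'^*z'=e'$, as required.

\emph{Step 4: the unitary.}
By Cuntz's theorem there is a partial isometry in $I$ from $e$ to $e'$.
Lift it to a contraction in $C_1$ whose only nonzero entry is the lower left one, $Z=\beta(p)Zp$.
Then the contraction $w=\beta(s_0)^*Zs_0$ satisfies
\[
wa=\beta(a)w,\qquad w^*wa=a,\qquad ww^*\beta(a)=\beta(a)\qquad(a\in A).
\]
Consequently the unitary
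\[
\tilde w=\begin{pmatrix}w&(1-ww^*)^{1/2}\\-(1-w^*w)^{1/2}&w^*\end{pmatrix}
\]
conjugates $a\oplus0$ to $\beta(a)\oplus0$.
Let $q$ be a tail projection annihilating $A\cup\beta(A)$.
Each $q_j$ is the sum of two projections equivalent to $q_j$ and to $1$.
So there are isometries $r_1,r_2\in\cN(A)$ with $r_1r_1^*+r_2r_2^*=1$ and $r_1(1-q)=1-q$.
The row $r=(r_1,r_2)$ satisfies $r(x\oplus0)r^*=x$ for $x\in A\cup\beta(A)$, and we take $u=r\tilde wr^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.ZFC}]
Only one implication needs proof.
We may assume that $A$ and $B$ are stable and that $\Phi\colon\cQ(A)\to\cQ(B)$ is an isomorphism.
The stable corona detects $\cO_\infty$-stability \cite[Theorem~B]{FS}, so $B$ is also $\cO_\infty$-stable.
By Theorem~\ref{T.cover}, $\Phi$ has a cover $\Psi$.

Let $(a_i)$ be dense in $A_{\le1}$, and write $\Psi(a_i)=[b_{n,i}]$ with $b_{n,i}\in B_{\le1}$.
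Regard $y_n=(b_{n,i})_i$ as a point of $(B_{\le1})^\bbN$, with the metric $\sum_i2^{-i}\|b_i-b_i'\|$.
The unitary group of $\cM(B)$ acts isometrically on this space by conjugation.
For reparametrizations $\eta,\eta'$, the automorphism $(\Psi^{\eta'})^{-1}\circ\Psi^\eta$ covers the identity.
By Proposition~\ref{P.Oinfty}, the restrictions of $\Psi^\eta$ and $\Psi^{\eta'}$ to $A$ are conjugate by a unitary in $\cN(B)$.
By Lemma~\ref{L.basic}\ref{basic.unitary}, the sequence $(y_n)$ satisfies the hypothesis of Lemma~\ref{L.Cauchy}.
After replacing $\Psi$ by $\Ad v\circ\Psi^\eta$, for a suitable unitary $v$ and a suitable $\eta$, we may thus assume that $\Psi$ restricts to a $*$-homomorphism $\psi\colon A\to B$.

Now apply the same argument to $\Psi^{-1}$.
After a further reparametrization, which does not change $\psi$, there are a $*$-homomorphism $\varphi\colon B\to A$ and a unitary $u\in\cN(A)$ with $\Psi^{-1}|_B=\Ad u\circ\varphi$.
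Therefore
\[
a=u\,\varphi(\psi(a))\,u^*,\qquad b=\Psi(u)\,\psi(\varphi(b))\,\Psi(u)^*\qquad(a\in A,\ b\in B).
\]
By Lemma~\ref{L.basic}\ref{basic.unitary}, both compositions are approximately unitarily equivalent to the identity.
Elliott's theorem gives $A\cong B$.
\end{proof}

\section{Covers of product form}\label{S.OCA}

We recall the statement of OCA \cite{Todorcevic}.
Let $\cX$ be a separable metrizable space, and let $K$ be an open subset of the space $[\cX]^2$ of its two-element subsets.
Then either $[\cY]^2\subseteq K$ for some uncountable $\cY\subseteq\cX$, or $\cX=\bigcup_{m\in\bbN}\cX_m$ with $[\cX_m]^2\cap K=\emptyset$ for all $m$.
This axiom can be forced over any model of ZFC.
We use it only in Lemma~\ref{L.OCA}.

\begin{definition}
A cover $\Psi\colon\cN(A)\to\cN(B)$ has \emph{product form} if there are maps $\psi_n\colon A_{\le1}\to B_{\le1}$ such that $\Psi[a_n]=[\psi_n(a_n)]$ for every sequence $(a_n)$ in $A_{\le1}$.
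\end{definition}

The maps $\psi_n$ need not be linear or continuous.
Product form clearly passes to compositions and reparametrizations.
It also passes to inverses.
Indeed, let $\psi_n'(b)$ minimize $\|\psi_n(a)-b\|$ over $a\in A_{\le1}$ up to $2^{-n}$.
Then $\Psi[\psi_n'(b_n)]=[b_n]$ for all contractions $b_n$, because $\Psi(A_\infty)=B_\infty$.

If Martin's Axiom is assumed as well, the next lemma follows from the lifting theorem of De Bondt and Vignati \cite{DV}, which extends \cite{DFV}.
Since we may pass to a subsequence, OCA alone suffices.
The colouring in the proof is of the type introduced by Veli\v ckovi\'c \cite{Velickovic}.

\begin{lemma}\label{L.OCA}
Assume OCA.
Let $A$ and $B$ be separable and stable, and let $\Psi\colon\cN(A)\to\cN(B)$ be a cover.
Then $\Psi^\eta$ has product form for some reparametrization $\eta$.
\end{lemma}

\begin{proof}
Identify $\bbN$ with the binary tree $T$, enumerated level by level.
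Fix countable dense sets $A_0\subseteq A_{\le1}$ and $B_0\subseteq B_{\le1}$.
A partial function $x$ from $T$ to $A_0$, extended by zero, defines an element of $A_\infty$.
By \eqref{eq.central}, we can represent its image under $\Psi$ by a function $\Lambda x\colon\dom x\to B_0$.
Again by \eqref{eq.central}, if $x$ and $x'$ are defined and equal on an infinite set $S$, then
\begin{equation}\label{eq.coherent}
\lim_{n\in S}\|\Lambda x(n)-\Lambda x'(n)\|=0.
\end{equation}

Let $\cX$ be the set of those $x$ whose domain is an infinite chain, and let $b(x)$ be the branch containing this chain.
Identify $x$ with the pair $(x,\Lambda x)$, regarded as a point of $((A_0\times B_0)\cup\{*\})^T$, where $*$ means ``undefined''.
Giving each factor the discrete topology makes $\cX$ separable and metrizable.
For $\e>0$, let $K_\e$ consist of the pairs $\{x,x'\}$ such that
\begin{itemize}
\item $b(x)\ne b(x')$,
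\item $x$ and $x'$ agree on $\dom x\cap\dom x'$, and
\item $\|\Lambda x(n)-\Lambda x'(n)\|>\e$ for some $n\in\dom x\cap\dom x'$.
\end{itemize}
These conditions are witnessed by the finite set $b(x)\cap b(x')$ together with one further node from each domain.
So $K_\e$ is open.

Suppose that $[\cY]^2\subseteq K_\e$ with $\cY$ uncountable.
Then $z=\bigcup\cY$ is a function.
By \eqref{eq.coherent}, the set
\[
G(x)=\{n\in\dom x\mid\|\Lambda x(n)-\Lambda z(n)\|>\e/2\}
\]
is finite for each $x\in\cY$.
There are only countably many possibilities for the finite function $\Lambda x|_{G(x)}$, so it is the same for two distinct $x,x'\in\cY$.
This pair fails the third condition, a contradiction.

By OCA, for each $\e\in\{1/k\mid k\ge1\}$ we can write $\cX=\bigcup_m\cX_{\e,m}$ with $[\cX_{\e,m}]^2\cap K_\e=\emptyset$.
Choose countable dense sets $\calD_{\e,m}\subseteq\cX_{\e,m}$, and a branch $b$ that differs from $b(d)$ for every $d$ in any of these sets.
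Let $\eta$ enumerate $b$.
From now on we identify $b$ with $\bbN$ through $\eta$, and put $\cX^b=\{x\in\cX\mid b(x)=b\}$.

We claim that for each such $\e$ there are maps $\psi_n\colon A_0\to B_0$ with
\begin{equation}\label{eq.claim}
\limsup_{n\in\dom x}\|\Lambda x(n)-\psi_n(x(n))\|\le2\e,\qquad x\in\cX^b.
\end{equation}
We define countably many candidates $(\psi_n^{m,h})_n$, indexed by $m\in\bbN$ and by finite partial functions $h$ from $b$ to $A_0$.
Let $n\in b$ and $a\in A_0$.
If $n$ lies above $\dom h$ and some $d\in\calD_{\e,m}$ satisfies $d|_{[0,n]}=h\cup\{(n,a)\}$, then fix one such $d$ and put
\[
\psi_n^{m,h}(a)=\Lambda d(n),\qquad\ell(m,h,n,a)=\max(b\cap b(d)).
\]
Otherwise define $\psi_n^{m,h}(a)$ arbitrarily, and put $\ell(m,h,n,a)=n$.

Let $x\in\cX_{\e,m}\cap\cX^b$, $n\in\dom x$ and $h=x|_{[0,n)}$.
If $\dom x$ does not meet the interval $(n,\ell(m,h,n,x(n))]$, then
\begin{equation}\label{eq.predict}
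\|\Lambda x(n)-\psi_n^{m,h}(x(n))\|\le\e.
\end{equation}
Indeed, a function $d$ as above exists by density, and the chosen one agrees with $x$ on their common domain.
Since $b(d)\ne b$ and $\{x,d\}\notin K_\e$, we get \eqref{eq.predict}.

Suppose that no candidate satisfies \eqref{eq.claim}.
For each $(m,h)$, choose a member of $\cX^b$ and an infinite subset of its domain on which the error exceeds $2\e$.
Shrink these countably many sets to pairwise disjoint infinite sets, and let $z\in\cX^b$ be the union of the corresponding restrictions.
By \eqref{eq.coherent}, for each $(m,h)$ there are infinitely many $n\in\dom z$ with
\begin{equation}\label{eq.bad}
\|\Lambda z(n)-\psi_n^{m,h}(z(n))\|>3\e/2.
\end{equation}
Let $(m_i)$ list every natural number infinitely often.
Recursively choose $n_0<n_1<\dots$ in $\dom z$ so that, with $h_i=z|_{\{n_0,\dots,n_{i-1}\}}$, the triple $(m_i,h_i,n_i)$ satisfies \eqref{eq.bad} and $n_{i+1}>\ell(m_i,h_i,n_i,z(n_i))$.
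The function $x=\bigcup_ih_i$ belongs to some $\cX_{\e,m}$.
Whenever $m_i=m$, \eqref{eq.predict} and \eqref{eq.bad} give $\|\Lambda x(n_i)-\Lambda z(n_i)\|>\e/2$.
This contradicts \eqref{eq.coherent} and proves the claim.

Finally, let $(\psi_n^k)_n$ satisfy \eqref{eq.claim} for $\e=1/k$.
Since the values $x(n)$ can be chosen freely, we have
\[
\limsup_n\sup_{a\in A_0}\|\psi_n^k(a)-\psi_n^l(a)\|\le4/l,\qquad l\le k.
\]
Let $k(n)\to\infty$ so slowly that $\psi_n^{k(n)}$ is uniformly within $5/l$ of $\psi_n^l$ for all $l\le k(n)$.
Then $\Psi^\eta[a_n]=[\psi_n^{k(n)}(a_n)]$ for all sequences in $A_0$.
It remains to precompose $\psi_n^{k(n)}$ with a map $A_{\le1}\to A_0$ that moves points by less than $2^{-n}$.
\end{proof}

The following is a uniform counterpart of Proposition~\ref{P.Oinfty}.
Its proof is a gliding hump argument in the spirit of Johnson and Parrott \cite{JP}.

\begin{proposition}\label{P.hump}
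Let $A$ be stable, and let $\beta$ be an automorphism of $\cN(A)$ that covers the identity and has product form.
Then there are unitaries $u_n\in\cM(A)$ such that $\beta=\Ad[u_n]$ on $A_\infty$.
\end{proposition}

\begin{proof}
Let $\beta_n$ and $\beta_n'$ witness the product form of $\beta$ and $\beta^{-1}$, and take $X=[X_n]$ as in \eqref{eq.X}.
Define a linear contraction $\gamma\colon\cN(A)\to A_\infty$ and maps $\gamma_n\colon A_{\le1}\to A_{\le1}$ by
\[
\gamma(x)=\tfrac12(\beta(x)-XxX^*),\qquad\gamma_n(a)=\tfrac12(\beta_n(a)-X_naX_n^*).
\]
We first show that $\gamma$ vanishes on $qA_\infty q$ for some tail projection $q$.
Let $A^{(j)}$ be the set of contractions that belong to $(q_j-q_{j'})A(q_j-q_{j'})$ for some $j'>j$.
It is dense in the unit ball of $q_jAq_j$.
So it suffices to prove that
\[
\delta_n=\inf_j\sup_{a\in A^{(j)}}\|\gamma_n(a)\|
\]
tends to zero.

Say that $j$ is \emph{$n$-beyond} $g\in A_{\le1}$ if $\|q_j\beta_n'(g^*)\|+\|q_jX_n^*g^*\|<2^{-n}$.
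For fixed $n$ and $g$, this holds for all large $j$.
Suppose that $j(n)$ is $n$-beyond $g_n$ for every $n$, and put $q=[q_{j(n)}]$ and $g=[g_n]$.
Then $q\beta^{-1}(g^*)=qX^*g^*=0$.
Since $2\gamma(x)g^*=\beta(x\beta^{-1}(g^*))-XxX^*g^*$, we obtain
\begin{equation}\label{eq.beyond}
\gamma(x)g^*=0\quad\text{for all }x\in\cN(A)q.
\end{equation}

For each $n$, recursively choose $0=j_{n,0}<j_{n,1}<\dots$ and contractions $a_{n,i}\in A$ such that
\begin{itemize}
\item $a_{n,i}$ lies in the corner of $A$ given by $q_{j_{n,i}}-q_{j_{n,i+1}}$,
\item $\|\gamma_n(a_{n,i})\|\ge\delta_n/2$, and
\item $j_{n,i+1}$ is $n$-beyond both $\gamma_n(a_{n,i})$ and $\gamma_n(\sum_{l\le i}a_{n,l})$.
\end{itemize}
The series $x_n=\sum_ia_{n,i}$ converges strictly to a contraction.
Put $x=[x_n]$.
Since $\gamma(x)\in A_\infty$, we can write $\gamma(x)=[g_n]$ with $g_n\in A_{\le1}$.
Choose $i(n)\ge1$ such that $j_{n,i(n)}$ is $n$-beyond $g_n$.
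Write $x=h+a+r$, where
\[
h=\Big[\sum_{l<i(n)}a_{n,l}\Big],\qquad a=[a_{n,i(n)}],\qquad r=\Big[\sum_{l>i(n)}a_{n,l}\Big].
\]
Three applications of \eqref{eq.beyond} give
\[
\gamma(a)\gamma(x)^*=0,\qquad\gamma(a)\gamma(h)^*=0,\qquad\gamma(r)\gamma(a)^*=0.
\]
By linearity $\gamma(a)\gamma(a)^*=0$.
As $\gamma(a)=[\gamma_n(a_{n,i(n)})]$, this shows that $\delta_n\to0$.

Now let $q$ be a tail projection with $\gamma(qA_\infty q)=0$, let $s$ be its associated isometry, and put $w=\beta(s)^*Xs$.
For $a\in A_\infty$ we have $\beta(sas^*)=Xsas^*X^*$, and so $\beta(a)=waw^*$.
It follows that
\[
\beta(a^*(1-w^*w)a)=\beta(a^*a)-\beta(a)^*\beta(a)=0.
\]
Since $w$ is a contraction, $(1-w^*w)A_\infty=0$.
Then also $ww^*\beta(a)=ww^*waw^*=\beta(a)$ for all $a\in A_\infty$, and Lemma~\ref{L.basic}\ref{basic.unitary} applies.
\end{proof}

We need two more facts about inner automorphisms of stable coronas.

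\begin{lemma}\label{L.inner}
Let $A$ be a stable \cstar-algebra.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{inner.limit} Every automorphism of $\cQ(A)$ that is a limit of inner automorphisms, uniformly on the unit ball, is trivial.
\item\label{inner.inj} If $\alpha$ is an automorphism of $A$ and $\bar\alpha$ is inner, then $\alpha=\Ad z$ for a unitary $z\in\cM(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x$ in $\cM(A)$ or $\cQ(A)$, let $\partial(x)$ be the supremum of $\|[x,y]\|$ over the contractions $y$ in the same algebra.
For $x\in\cM(A)$ we have $\|x-s_j^*xs_j\|\le\partial(x)$, so \eqref{eq.tail} gives
\begin{equation}\label{eq.partial}
\|x\|\le\|\pi(x)\|+\partial(x).
\end{equation}

\ref{inner.limit}:
Let $w\in\cQ(A)$ be a unitary with $\partial(w)<\e\le1/8$.
We claim that there is a unitary $Z\in\cM(A)$ with $\|\pi(Z)-w\|\le5\e$ and $\partial(Z)\le9\e$.
Lift $w$ to a contraction $T$ and put $T_j=s_j^*Ts_j$.
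Then $\|\pi(T_j)-w\|<\e$.
For any contractions $y_j\in\cM(A)$, the contraction $y=\sum_js_jy_js_j^*$ satisfies $s_j^*[T,y]s_j=[T_j,y_j]$.
By \eqref{eq.tail}, $\limsup_j\partial(T_j)\le\partial(w)$.
Fix $W=T_j$ with $\partial(W)<\e$.
By \eqref{eq.partial}, both $1-W^*W$ and $1-WW^*$ have norm at most $4\e$.
So $Z=W|W|^{-1}$ is a unitary within $4\e$ of $W$, which proves the claim.

Now let $\Xi=\lim_n\Ad u_n$.
Passing to a subsequence, we may assume $\partial(u_n^*u_{n+1})<2^{-n-3}$.
Apply the claim to $u_n^*u_{n+1}$ with $\e=2^{-n-3}$ to obtain $Z_n$, and put $Y_n=Z_0\cdots Z_{n-1}$.
The automorphisms $\Ad Y_n$ and their inverses converge uniformly on the unit ball of $\cM(A)$.
The limit of $\Ad Y_n$ is therefore the extension of an automorphism $\alpha$ of $A$.
Moreover,
\[
\|u_{n+1}\pi(Y_{n+1})^*-u_n\pi(Y_n)^*\|=\|u_n^*u_{n+1}-\pi(Z_n)\|\le5\cdot2^{-n-3}.
\]
So $u_n\pi(Y_n)^*$ converges to a unitary $u$, and $\Xi=\Ad u\circ\bar\alpha$.

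\ref{inner.inj}:
Let $\bar\alpha=\Ad u$, and lift $u$ to $T\in\cM(A)$.
Then $\Delta(x)=\alpha(x)T-Tx$ belongs to $A$ for every $x\in\cM(A)$.
Put $z_j=\alpha(s_j)^*Ts_j$, so that $\pi(z_j)=u$.
For reparametrizations $\eta,\eta'$ and $x=\sum_is_{\eta'(i)}s_{\eta(i)}^*$ we have
\[
z_{\eta(i)}-z_{\eta'(i)}=\alpha(s_{\eta'(i)})^*\Delta(x)s_{\eta(i)}\to0.
\]
Thus $z_j$ converges in norm to a lift $z$ of $u$.
For $y\in\cM(A)$ and $x=\sum_js_jys_j^*$ we have
\[
\alpha(y)z_j-z_jy=\alpha(s_j)^*\Delta(x)s_j\to0,
\]
so $\alpha(y)z=zy$.
Hence $1-z^*z$ and $1-zz^*$ are central elements of $\cM(A)$ that belong to $A$.
They vanish by \eqref{eq.partial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.OCA}]
We may assume that $A$ and $B$ are stable.
Let $\Phi\colon\cQ(A)\to\cQ(B)$ be an isomorphism.
By Theorem~\ref{T.cover} and Lemma~\ref{L.OCA}, it has a cover $\Psi$ of product form, given by maps $\psi_n$.

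For reparametrizations $\eta,\eta'$, Proposition~\ref{P.hump} applies to $\Psi^\eta\circ(\Psi^{\eta'})^{-1}$.
It gives unitaries $v_n\in\cM(B)$ such that
\[
\|\psi_{\eta(n)}(a_n)-v_n\psi_{\eta'(n)}(a_n)v_n^*\|\to0
\]
for every sequence $(a_n)$ in $A_{\le1}$.
Since the sequence is arbitrary, the convergence is uniform on $A_{\le1}$.
We can thus apply Lemma~\ref{L.Cauchy} to the space of all maps $A_{\le1}\to B_{\le1}$ with the uniform metric.
After replacing $\Psi$ by a suitable $\Ad v\circ\Psi^\eta$, we may assume that $\psi_n$ converges uniformly to a map $\alpha$.
Then $\Psi[a_n]=[\alpha(a_n)]$ for all sequences in $A_{\le1}$.
In particular $\Psi$ maps $A$ into $B$, so $\alpha$ extends to an injective $*$-homomorphism $A\to B$.
Its range is dense because $B\subseteq\Psi(A_\infty)$.
So $\alpha$ is an isomorphism.

For every bounded sequence $(x_n)$ in $\cM(A)$, the element $\Psi[x_n]-[\alpha(x_n)]$ annihilates $B_\infty$.
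Let $u_n\in\cQ(B)$ witness that $\Psi$ covers $\Phi$.
By Lemma~\ref{L.basic}\ref{basic.ann},
\[
\|u_n\Phi(\pi(x_n))u_n^*-\bar\alpha(\pi(x_n))\|\to0.
\]
Again the sequence is arbitrary, so $\Ad u_n^*\to\Phi\circ\bar\alpha^{-1}$ uniformly on the unit ball.
By Lemma~\ref{L.inner}\ref{inner.limit}, $\Phi\circ\bar\alpha^{-1}$ is trivial, and hence so is $\Phi$.

Statement (1) follows at once.
The natural map $\Out(A)\to\Out(\cQ(A))$ is surjective by what we have proved, and injective by Lemma~\ref{L.inner}\ref{inner.inj}.
Finally, the Picard group is a Morita invariant, and it agrees with $\Out$ for $\sigma$-unital stable algebras \cite[\S3]{BGR}.
This gives (2).
\end{proof}

\section{Applications and concluding remarks}\label{S.Applications}

We begin with Sakai's question in its original setting.

\begin{corollary}
Let $A$ and $B$ be separable, simple, non-unital \cstar-algebras with $\cQ(A)\cong\cQ(B)$.
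Then $A\cong B$ in each of the following cases.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Both algebras are $\cO_\infty$-stable.
\item OCA holds, and each of the two algebras is stable or purely infinite.
\end{enumerate}
\end{corollary}

\begin{proof}
Simple $\cO_\infty$-stable algebras are purely infinite.
By Zhang's dichotomy, non-unital separable simple purely infinite algebras are stable; see \cite[\S4.1]{Rordam} for both facts.
Now apply Theorems~\ref{T.OCA} and~\ref{T.ZFC}.
\end{proof}

For example, the stable coronas of $\cO_2$ and of the non-nuclear algebra $\cO_2\otimes\mathrm C^*_r(\mathbb F_2)$ are not isomorphic.
Neither $K$-theory nor absorption of strongly self-absorbing \cstar-algebras distinguishes these two algebras.

The remaining corollaries hold in ZFC.
The first extends \cite[Corollary~5.3]{FS} from tensorial absorption to all axiomatizable properties.

\begin{corollary}\label{C.ultra}
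Let $A$ and $B$ be $\sigma$-unital stable \cstar-algebras with $\cQ(A)\cong\cQ(B)$.
For every free ultrafilter $\cU$ on $\bbN$ there is an isomorphism of ultrapowers $\cM(A)_\cU\to\cM(B)_\cU$ that maps $A_\cU$ onto $B_\cU$.
In particular, $A$ and $B$ are elementarily equivalent, and so are $\cM(A)$ and $\cM(B)$.
\end{corollary}

\begin{proof}
The ultrapower $\cM(A)_\cU$ is the quotient of $\cN(A)$ by the ideal generated by the projections $1_S$ with $S\notin\cU$.
The image of $A_\infty$ in it is $A_\cU$.
Apply Theorem~\ref{T.cover}, \eqref{eq.central} and \L o\'s's theorem.
\end{proof}

By \cite[Corollary~5.4]{FS}, the Calkin algebra is not the corona of a separable Jiang--Su stable algebra.
Among stable algebras we can exclude every other candidate.

\begin{corollary}
If $B$ is $\sigma$-unital and stable and $\cQ(B)\cong\cQ(\cK)$, then $B\cong\cK$.
\end{corollary}

\begin{proof}
Suppose that $J$ is a proper ideal of $B$ and $0\ne b\in J$.
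Then $\pi(\sum_js_jbs_j^*)$ is a nonzero element in the kernel of the nonzero map $\cQ(B)\to\cQ(B/J)$.
Since the Calkin algebra is simple, it follows that $B$ is simple.
By Corollary~\ref{C.ultra}, there is a nonzero projection $e\in B_\cU$ with $eB_\cU e=\bbC e$.
Represent it by projections $e_n\in B$.
A \cstar-algebra of dimension at least two contains two orthogonal positive elements of norm one, so $e_nBe_n$ is one-dimensional for some $n$.
Hence $B$ is the algebra of compact operators on a Hilbert space.
Being $\sigma$-unital and stable, it is isomorphic to $\cK$.
\end{proof}

An isomorphism $\Phi$ between coronas of separable \cstar-algebras is \emph{topologically trivial} if the set of pairs of contractions $(x,y)$ with $\Phi(\pi(x))=\pi(y)$ is Borel for the strict topologies.
The next corollary answers \cite[Question~A(b)]{Vignati} for stable coronas.
It uses the same absoluteness argument as \cite{MV}.

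\begin{corollary}
Every topologically trivial isomorphism between coronas of separable stable \cstar-algebras is trivial.
\end{corollary}

\begin{proof}
Fix codes for the two algebras and for the Borel set.
The assertion that this set defines an isomorphism is $\mathbf\Pi^1_2$, and the assertion that the isomorphism is trivial is $\mathbf\Sigma^1_2$.
By Shoenfield's theorem, both are absolute between the universe and a forcing extension satisfying OCA.
Theorem~\ref{T.OCA} applies in that extension.
\end{proof}

\begin{remark}
Two problems are not settled here.
The first is whether Theorem~\ref{T.ZFC} holds without $\cO_\infty$-stability.
Step 1 of Proposition~\ref{P.Oinfty} is valid for every separable stable $A$, but in general we cannot pass from equality of $K_0$-classes to equivalence of projections.
The second is to describe the isomorphisms between coronas of arbitrary separable simple \cstar-algebras that are not stable.
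Our arguments use the isometries $s_j$ throughout and do not apply to such algebras.
\end{remark}

\end{document}
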